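\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Observation}[Theorem]{Observation}
\newtheorem{Problem}[Theorem]{Problem}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\hor}{hor}
\newcommand{\U}{\mathcal{U}}
\newcommand{\EE}{\mathbb{E}}
\numberwithin{equation}{section}

\title{Markov type versus Property A}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{compression, entropy, exact groups, Markov type, partitions of unity, Property A, superreflexivity}
\subjclass[2020]{Primary 51F30; Secondary 46B85, 20F65, 60J10}

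\begin{document}

\begin{abstract}
Guentner and Kaminker proved that a group is exact if its Hilbert space compression exceeds $1/2$. We settle the problem of extending that criterion beyond the Hilbert space. A graph of bounded degree has Property A if it maps to a space of Markov type $p$ with compression exceeding $1/p$. In particular, every graph of bounded degree that embeds quasi-isometrically in a superreflexive Banach space has Property A, and it has positive Hilbert space compression as well. We find the exact threshold for every infinite-dimensional UMD space; for $L_q$, $1<q<\infty$, it is $\max(1/q,1/2)$. The criteria for Property A come from one theorem on arbitrary metric spaces, which also contains the theorems of Tu and Ozawa on subexponential growth.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is a link between two ways in which a metric space can be far from an expander: Property A in coarse geometry and Markov type in the nonlinear theory of Banach spaces. The first one asks for slowly varying partitions of unity. The second one says that reversible random walks move slowly. Our aim is to construct the partitions of unity out of the random walks, and thereby to decide how well a graph can embed in a Banach space without having Property A.

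Property A was introduced by G.~Yu \cite{Yu}. It implies coarse embeddability in the Hilbert space, and for countable groups it is equivalent to exactness \cite{HR}, \cite{Oz1}. Coarse embeddability does not imply Property A, even for spaces of bounded geometry \cite{AGS}. However, Guentner and Kaminker \cite{GK} showed that a finitely generated group is exact if it has a Hilbert space embedding with compression better than $\sqrt r$. Naor and Peres \cite{NP} extended the equivariant version of that theorem, whose conclusion is amenability, to uniformly smooth Banach spaces.

As far as we know, the non-equivariant version has remained open for such spaces, including $L_q$ with $q>2$. The proof in \cite{GK} depends on positive definite kernels, and $L_q$ does not embed coarsely in the Hilbert space when $q>2$ \cite{JR}. Arzhantseva and Tessera \cite{AT} list the problem of whether a graph of bounded degree can embed coarsely in some $L_q$ but not in the Hilbert space, and we are not aware of an earlier answer even for quasi-isometric embeddings in $L_q$. For general superreflexive targets some assumption on compression is necessary, as a recent construction \cite{Super} embeds expanders coarsely in such a space.

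We prove that compression better than $r^{1/p}$ in any space of Markov type $p$ implies Property A (see \ref{CompressionCor}). For graphs of bounded degree this gives the following implications, of which the two leaving Markov type are new:
$$
\xymatrix@C=1.5pc{
\txt{quasi-isometric embedding\\ in a superreflexive space}\ar[r] & \txt{Markov type\\ $p>1$}\ar[r]\ar[d] & \txt{Property A}\ar[d]\\
& \txt{positive Hilbert\\ space compression}\ar[r] & \txt{coarse embedding in\\ the Hilbert space}
}
$$
The exponent $1/p$ cannot be lowered (see \ref{UMDThm}).

Markov type is due to Ball \cite{Ball}. It was used to bound distortion of graphs of large girth by Linial, Magen, and Naor \cite{LMN}, and to bound compression of amenable groups by Austin, Naor, and Peres \cite{ANP}. Our proof combines it with two known ideas. The first is that small entropy increments make the distributions of a walk almost invariant. That idea goes back to Kaimanovich and Vershik \cite{KV}, was made quantitative in \cite{EK} and \cite{BDKY}, and was used to rule out expanders by Salez \cite{Salez}. The second is that Property A may be tested against one system of weights at a time, as in \cite{BNSWW} and \cite{Elek}. The entropy proof of Property A in Ozawa \cite{Oz2} is also closely related. To use these ideas with no assumption on the local geometry, we replace entropy by a bounded variant and apply it to the members of a partition rather than to points.

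\subsection{Organization of the paper}
In Section \ref{BasicSection} we attach two functions to a map of metric spaces. One counts the members of a partition seen from a ball, and the other measures how far random walks escape.

In Section \ref{EntropySection} we estimate entropy increments of a single reversible chain.

In Section \ref{PUSection} we pass from estimates on average to estimates at every point.

In Section \ref{PropASection} we prove the main theorem and deduce the criteria for Property A.

In Section \ref{HilbertSection} we bound Hilbert space compression from below by compression in spaces of Markov type.

In Section \ref{GirthSection} we use graphs of large girth to show that the exponents in Section \ref{PropASection} are optimal.

In Section \ref{GroupsSection} we give applications to groups acting on hyperbolic spaces and to groups of diffeomorphisms.

\section{Basic concepts}\label{BasicSection}

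All balls $B(x,r)$ are closed. Graphs are infinite, connected, and equipped with the path metric, unless they are explicitly said to be finite. A map $f:X\to M$ of metric spaces is \textbf{bornologous} if for each $R$ there is $R'$ such that $d(x,y)\le R$ implies $d(f(x),f(y))\le R'$.

\begin{Definition}[\cite{Yu}]
A metric space $X$ has \textbf{Property A} if for all $R,\epsilon>0$ there are $S>0$ and non-empty finite sets $A(x)\subset B(x,S)\times\mathbb N$, $x\in X$, such that $d(x,y)\le R$ implies
$$|A(x)\triangle A(y)|<\epsilon\cdot|A(x)\cap A(y)|.$$
\end{Definition}

\subsection{Growth via horizons}

A family of subsets of $X$ is \textbf{uniformly bounded} if the diameters of its members have a common bound. Following Cencelj, Dydak, and Vavpeti\v c \cite{CDV}, we write
$$\hor(A,\U)=\{U\in\U\mid U\cap A\ne\emptyset\}$$
and call it the \textbf{horizon} of $A$. Members of partitions are non-empty.

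\begin{Definition}\label{GrowthDef}
Let $f:X\to M$ be a map of metric spaces and $r\ge0$. The \textbf{horizon growth} $N_f(r)$ is the least $N$ for which $X$ has a uniformly bounded partition $\U$ satisfying
$$|\hor(f^{-1}(B(f(x),r)),\U)|\le N\quad\text{for all }x\in X.$$
If there is no such $N$, then $N_f(r)=\infty$.
\end{Definition}

The function $N_f$ is non-decreasing. The partition, and the bound on the diameters of its members, may depend on $r$.

\begin{Observation}\label{GrowthObs}
a. $N_f(r)\le\sup_x|f^{-1}(B(f(x),r))|$.\\
b. Suppose $X$ has a uniformly bounded cover of multiplicity at most $N$ such that every $r$-ball lies in one of its members. Then $N_{\mathrm{id}_X}(r)\le N$.
\end{Observation}

\begin{proof}
For a) use the partition into points. For b) assign to each $y$ a member $V(y)$ of the cover containing $B(y,r)$, and partition $X$ into the fibers of $y\mapsto V(y)$. If $y\in B(x,r)$, then $x\in V(y)$. Hence $B(x,r)$ meets at most $N$ fibers.
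\end{proof}

\begin{Definition}
The \textbf{compression} of a Lipschitz map $f:X\to M$ defined on a graph is
$$\rho_f(n)=\inf\{d(f(x),f(y))\mid d(x,y)\ge n\}.$$
The \textbf{compression exponent} $\alpha_M(X)$ is the supremum of those $\alpha\ge 0$ for which some Lipschitz map $f:X\to M$ satisfies $\liminf_{n\to\infty}\rho_f(n)/n^\alpha>0$.
\end{Definition}

\subsection{Escape via Markov chains}

By a \textbf{chain} we mean a stationary reversible Markov chain $(Z_s)_{s\ge0}$ on a finite set. Equivalently, a chain is a symmetric probability measure $\kappa$ on the square of a finite set, namely the law of $(Z_0,Z_1)$. Its marginal $\pi$ is the law of each $Z_s$, and the transition probabilities are $P(x,y)=\kappa(x,y)/\pi(x)$. We discard the states with $\pi(x)=0$.

\begin{Definition}[\cite{Ball}]
A metric space $M$ has \textbf{Markov type} $p\ge1$ if there is $C$ such that
$$\EE\, d(g(Z_0),g(Z_t))^p\le C^p\cdot t\cdot\EE\, d(g(Z_0),g(Z_1))^p$$
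for every chain, every map $g$ from its states to $M$, and every $t\ge1$.
\end{Definition}

We need only a weaker, large scale condition.

\begin{Definition}
$M$ has \textbf{large scale Markov type} $p$ if for each $R>0$ there is $T>0$ such that
$$\EE\, d(g(Z_0),g(Z_t))\le T\cdot t^{1/p}\quad\text{for all }t\ge1,$$
whenever the chain and the map $g$ satisfy $d(g(Z_0),g(Z_1))\le R$ almost surely.
\end{Definition}

Markov type $p$ implies large scale Markov type $p$, by H\"older's inequality. The large scale condition passes to every space that embeds quasi-isometrically in $M$.

\begin{Remark}\label{ExamplesRemark}
We will use the following known facts.\\
a. Every metric space has Markov type $1$, by the triangle inequality.\\
b. A Banach space with an equivalent $p$-uniformly smooth norm has Markov type $p$ \cite{NPSS}. Every superreflexive space has such a norm for some $p>1$ \cite{Pisier}. For $L_q$ and for the Schatten class $S_q$, $1<q<\infty$, one can take $p=\min(q,2)$.\\
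c. Alexandrov spaces of non-negative curvature have Markov type $2$ \cite{Ohta}.\\
d. Spaces of finite Assouad--Nagata dimension have Markov type $2$ \cite{DLP}.\\
e. In a $\delta$-hyperbolic geodesic space one has
$$\EE\, d(g(Z_0),g(Z_t))^2\le Ct\cdot\EE\, d(g(Z_0),g(Z_1))^2+C\delta^2(\log t)^2$$
with a universal constant $C$ \cite{NPSS}. Hence such spaces have large scale Markov type $2$.
\end{Remark}

\begin{Definition}\label{EscapeDef}
Let $f:X\to M$ be bornologous. Its \textbf{escape function} is
$$e_f(R,t)=\sup\ \EE\, d(f(Z_0),f(Z_s)),$$
where the supremum is over all $0\le s\le t$ and all chains on finite subsets of $X$ with $d(Z_0,Z_1)\le R$ almost surely.
\end{Definition}

The escape function is finite. If $M$ has large scale Markov type $p$, then for each $R$ there is $T>0$ such that $e_f(R,t)\le T\cdot t^{1/p}$ for all $t\ge 1$.

\section{Entropy of chains}\label{EntropySection}

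The Shannon entropy of a walk can be large because of rare excursions that meet many members of a partition. We avoid that difficulty by modifying entropy below a level $\eta>0$. For $u\in[0,1]$ put
$$\psi(u)=u\cdot\log\frac{1+\eta}{u+\eta},\qquad h(u)=\sqrt{u+\eta}-\sqrt\eta.$$

\begin{Lemma}\label{CalculusLemma}
For all $u,m\in[0,1]$ one has\\
a. $0\le\psi(u)\le u\cdot\log(1+1/\eta)$,\\
b. $u-2\sqrt{\eta u}\le h(u)^2\le u$,\\
c. $\psi(u)\le\psi(m)+\psi'(m)(u-m)-\frac12(h(u)-h(m))^2$.
\end{Lemma}

\begin{proof}
Part a) is clear. Part b) follows from $\max(\sqrt u-\sqrt\eta,0)\le h(u)\le\sqrt u$. To see c), notice that
$$\psi''(u)=-\frac1{u+\eta}-\frac{\eta}{(u+\eta)^2}\le-\frac1{u+\eta}.$$
By Taylor's formula,
$$\psi(u)\le\psi(m)+\psi'(m)(u-m)-\frac{(u-m)^2}{2(\max(u,m)+\eta)}.$$
On the other hand,
$$(h(u)-h(m))^2=\frac{(u-m)^2}{(\sqrt{u+\eta}+\sqrt{m+\eta})^2}\le\frac{(u-m)^2}{\max(u,m)+\eta}.\qedhere$$
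\end{proof}

Consider a chain $\kappa$ on a finite subset of $X$ and a partition $\U$ of $X$. For a state $x$ and a member $U\in\U$ put
\begin{equation}\label{XiDef}
\nu_s(x)(U)=\mathbb P(Z_s\in U\mid Z_0=x),\qquad \xi_s(x)(U)=h(\nu_s(x)(U)).
\end{equation}
As $h(0)=0$, each $\xi_s(x)$ is a finitely supported vector in $l_2(\U)$.

\begin{Proposition}\label{IncrementProp}
For every integer $t\ge1$ there is $0\le s<t$ such that
$$\sum_{x,y}\kappa(x,y)\cdot\|\xi_s(y)-\xi_{s+1}(x)\|_2^2\le\frac{2\log(1+1/\eta)}{t}.$$
\end{Proposition}

\begin{proof}
Let
$$b_s=\sum_x\pi(x)\sum_{U\in\U}\psi(\nu_s(x)(U)).$$
By \ref{CalculusLemma}a), $0\le b_s\le\log(1+1/\eta)$ for all $s$. Hence there is $s<t$ with $b_{s+1}-b_s\le\log(1+1/\eta)/t$.

Apply \ref{CalculusLemma}c) with $u=\nu_s(y)(U)$ and $m=\nu_{s+1}(x)(U)$, multiply by $\kappa(x,y)$, and sum over $x$, $y$, and $U$. The linear terms cancel for each $x$ and $U$, because
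$$\sum_yP(x,y)\cdot\nu_s(y)=\nu_{s+1}(x).$$
Both marginals of $\kappa$ equal $\pi$, so we obtain
$$b_s\le b_{s+1}-\frac12\sum_{x,y}\kappa(x,y)\cdot\|\xi_s(y)-\xi_{s+1}(x)\|_2^2.\qedhere$$
\end{proof}

\section{Creation of partitions of unity}\label{PUSection}

Throughout this section we fix a bornologous map $f:X\to M$, a number $R>0$, an integer $t\ge1$, and a number
$$r\ge30\cdot e_f(R,t).$$
We also fix a partition $\U$ of $X$ and an integer $N$ such that each of the sets
$$H(x)=\hor(f^{-1}(B(f(x),r)),\U),\qquad x\in X,$$
has at most $N$ elements. Put
$$\beta=\frac{12\log(1+400N)}{t}.$$

Call a map $\xi:X\to l_2(\U)$ \textbf{admissible} if, for every $x$, the vector $\xi(x)$ has non-negative coordinates, has norm at most $1$, and vanishes outside of $\hor(B(x,tR),\U)$. By $\|\xi(x)\|_{H(x)}$ we mean the norm of the restriction of $\xi(x)$ to $H(x)$.

\subsection{Estimates on average}

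\begin{Lemma}\label{AverageLemma}
Let $F\subset X$ be finite. Let $a$ be a probability measure on $F$, and let $w$ be a symmetric probability measure on $\{(x,y)\in F\times F\mid d(x,y)\le R\}$. There is an admissible map $\xi$, with $\xi(x)(U)=0$ unless $x\in F$ and $U\in\hor(F,\U)$, such that
$$\sum_xa(x)\cdot\|\xi(x)\|_{H(x)}^2\ge\frac45\qquad\text{and}\qquad\sum_{x,y}w(x,y)\cdot\|\xi(x)-\xi(y)\|_2^2\le\beta.$$
\end{Lemma}

\begin{proof}
Let $w_1$ be the marginal of $w$. Consider the chain
$$\kappa(x,y)=\frac13\Bigl(w(x,y)+\bigl(w_1(x)+a(x)\bigr)\cdot\mathbf 1_{x=y}\Bigr).$$
Its jumps have length at most $R$, and its marginal satisfies $\pi\ge a/3$. Put $\eta=1/(400N)$ and choose $s<t$ as in \ref{IncrementProp}. Let $\xi(x)=\xi_s(x)$ if $\pi(x)>0$, and let $\xi(x)=0$ otherwise. The map $\xi$ is admissible by \ref{CalculusLemma}b) and because $d(Z_0,Z_s)\le tR$. It vanishes where required.

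For states $x,y$ put $D(x,y)=\|\xi_s(y)-\xi_{s+1}(x)\|_2^2$. Then
$$\|\xi(x)-\xi(y)\|_2^2\le2D(x,x)+2D(x,y),$$
and therefore
\begin{align*}
\sum_{x,y}w(x,y)\|\xi(x)-\xi(y)\|_2^2&\le2\sum_xw_1(x)D(x,x)+2\sum_{x,y}w(x,y)D(x,y)\\
&\le6\sum_{x,y}\kappa(x,y)D(x,y)\le\beta.
\end{align*}

For a state $x$ let $\tau(x)=\mathbb P(d(f(Z_s),f(x))>r\mid Z_0=x)$. Since $\EE\, d(f(Z_0),f(Z_s))\le r/30$, Markov's inequality gives $\sum_x\pi(x)\tau(x)\le1/30$. Consequently $\sum_xa(x)\tau(x)\le1/10$.

If $d(f(Z_s),f(x))\le r$, then the member of $\U$ containing $Z_s$ belongs to $H(x)$. Thus $\nu_s(x)$ has mass at least $1-\tau(x)$ on $H(x)$. By \ref{CalculusLemma}b) and the Cauchy--Schwarz inequality,
$$\|\xi(x)\|_{H(x)}^2\ge1-\tau(x)-2\sqrt{\eta N}=\frac9{10}-\tau(x).$$
Averaging with respect to $a$ completes the proof.
\end{proof}

\subsection{Estimates at every point}

\begin{Proposition}\label{KernelProp}
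There is an admissible map $\xi:X\to l_2(\U)$ satisfying the following conditions:\\
a. $\|\xi(x)\|_{H(x)}^2\ge4/5$ for all $x\in X$,\\
b. $\|\xi(x)-\xi(y)\|_2^2\le\beta$ whenever $d(x,y)\le R$.
\end{Proposition}

\begin{proof}
Replace $\xi$ by its coordinatewise square $\phi$. Admissible maps then form a compact convex subset $K$ of $[0,1]^{X\times\U}$ with the product topology. Conditions a) and b) say that the functions
\begin{align*}
G_x(\phi)&=\frac45-\sum_{U\in H(x)}\phi(x)(U),\\
G_{x,y}(\phi)&=\sum_{U\in\U}\Bigl(\sqrt{\phi(x)(U)}-\sqrt{\phi(y)(U)}\Bigr)^2-\beta,\qquad d(x,y)\le R,
\end{align*}
are all non-positive. These functions are convex, as $(u,v)\mapsto\sqrt{uv}$ is concave. Each $G_x$ is continuous, as $H(x)$ is finite, and each $G_{x,y}$ is lower semicontinuous. By compactness it suffices to make them non-positive for $x,y$ in a given non-empty finite set $F$.

Let $K_F$ consist of those $\phi\in K$ that vanish outside of $F\times\hor(F,\U)$. It is a compact convex subset of a finite-dimensional space, and our functions are continuous on it. As $G_{x,y}=G_{y,x}$, any convex combination of the functions indexed by $F$ can be written as
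$$\lambda\sum_xa(x)G_x+(1-\lambda)\sum_{x,y}w(x,y)G_{x,y},$$
with $0\le\lambda\le1$ and with $a,w$ as in \ref{AverageLemma}. By that lemma, the combination is non-positive at some point of $K_F$. The minimax theorem \cite{Sion} provides one point of $K_F$ at which all convex combinations are non-positive.
\end{proof}

\begin{Corollary}\label{PUCor}
There are probability vectors $\phi(x)\in l_1(\U)$, $x\in X$, such that\\
a. the support of $\phi(x)$ lies in $\hor(B(x,tR),\U)$ and has at most $16N$ elements,\\
b. $\|\phi(x)-\phi(y)\|_1\le8\sqrt\beta$ whenever $d(x,y)\le R$.
\end{Corollary}

\begin{proof}
Take $\xi$ from \ref{KernelProp} and put
$$\zeta(x)(U)=\max\Bigl(\xi(x)(U)-\frac1{4\sqrt N},\,0\Bigr).$$
Since $\|\xi(x)\|_2\le1$, the support of $\zeta(x)$ has at most $16N$ elements. Also,
$$\|\zeta(x)\|_2\ge\|\xi(x)\|_{H(x)}-\frac14>\frac12,\qquad\|\zeta(x)-\zeta(y)\|_2\le\|\xi(x)-\xi(y)\|_2.$$
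Hence the unit vectors $\hat\zeta(x)=\zeta(x)/\|\zeta(x)\|_2$ satisfy $\|\hat\zeta(x)-\hat\zeta(y)\|_2\le4\sqrt\beta$ for $d(x,y)\le R$. Let $\phi(x)$ be the coordinatewise square of $\hat\zeta(x)$. Then
$$\|\phi(x)-\phi(y)\|_1\le\|\hat\zeta(x)+\hat\zeta(y)\|_2\cdot\|\hat\zeta(x)-\hat\zeta(y)\|_2\le8\sqrt\beta.\qedhere$$
\end{proof}

\section{Property A}\label{PropASection}

The main result of this section is that a space has Property A if its random walks are too slow to see exponentially many members of a uniformly bounded partition. No assumption of bounded geometry is made, and the map is not required to be an embedding.

\begin{Theorem}\label{MainThm}
Let $f:X\to M$ be a bornologous map of metric spaces. If
$$\liminf_{t\to\infty}\frac{\log N_f(30\cdot e_f(R,t))}{t}=0$$
for every $R>0$, then $X$ has Property A.
\end{Theorem}

\begin{proof}
Fix $R>0$ and $0<\delta<1/3$. Choose $t$ so that $N=N_f(30\cdot e_f(R,t))$ is finite and the number $\beta$ of Section \ref{PUSection} satisfies $8\sqrt\beta\le\delta$. Choose a uniformly bounded partition $\U$ realizing $N$, and let $D$ bound the diameters of its members. Take $\phi$ from \ref{PUCor}.

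It remains to convert a partition of unity of bounded multiplicity into Yu's sets. We do it by rounding, as in \cite{HR} and, for large scale finitistic spaces, in \cite{CDV}. Pick an integer $m\ge16N/\delta$. Round each coordinate of $m\cdot\phi(x)$ up or down to an integer $k(x)(U)$ in such a way that the sum remains $m$. Zero coordinates stay zero, so
$$\|k(x)-m\cdot\phi(x)\|_1\le16N\le\delta m.$$
Pick a point $x_U$ in each $U\in\U$. Those points are distinct. Put
$$A(x)=\{(x_U,j)\mid U\in\U,\ 1\le j\le k(x)(U)\}.$$
Then $|A(x)|=m$ and $A(x)\subset B(x,tR+D)\times\mathbb N$. If $d(x,y)\le R$, then
$$|A(x)\triangle A(y)|=\|k(x)-k(y)\|_1\le3\delta m,$$
and so $|A(x)\cap A(y)|\ge m-3\delta m/2>m/2$. Thus
$$|A(x)\triangle A(y)|<6\delta\cdot|A(x)\cap A(y)|.\qedhere$$
\end{proof}

\begin{Theorem}\label{MarkovThm}
Suppose $M$ has large scale Markov type $p$ and $f:X\to M$ is bornologous. If
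$$\liminf_{r\to\infty}\frac{\log N_f(r)}{r^p}=0,$$
then $X$ has Property A.
\end{Theorem}

\begin{proof}
Given $R$, pick $T>0$ with $e_f(R,t)\le T\cdot t^{1/p}$ for all $t\ge1$. Choose $r_i\to\infty$ so that $\log N_f(r_i)/r_i^p\to0$, and put $t_i=\lfloor(r_i/(30T))^p\rfloor$. For large $i$ we have $30\cdot e_f(R,t_i)\le r_i$ and $t_i\ge\frac12(r_i/(30T))^p$. Apply \ref{MainThm}.
\end{proof}

\begin{Remark}
Take $p=1$ and $f=\mathrm{id}_X$. In view of \ref{GrowthObs}, we recover the theorem of Tu \cite{Tu} on spaces of subexponential volume growth and the theorem of Ozawa \cite{Oz2} on spaces of subexponential asymptotic dimension growth. For subsets of a space of Markov type $2$, Theorem \ref{MarkovThm} raises the allowed growth in both results from $e^{o(r)}$ to $e^{o(r^2)}$.
\end{Remark}

Here is the extension of the Guentner--Kaminker theorem.

\begin{Corollary}\label{CompressionCor}
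Let $X$ be a graph of bounded degree and let $M$ have large scale Markov type $p$. If there is a Lipschitz map $f:X\to M$ with
$$\limsup_{n\to\infty}\frac{\rho_f(n)}{n^{1/p}}=\infty,$$
then $X$ has Property A. In particular, that is so if $\alpha_M(X)>1/p$.
\end{Corollary}

\begin{proof}
Let $D\ge2$ bound the degrees. Choose $n_i\to\infty$ with $\rho_f(n_i)/n_i^{1/p}\to\infty$ and put $r_i=\rho_f(n_i)/2$. Then $r_i\to\infty$. For large $i$ the set $f^{-1}(B(f(x),r_i))$ lies in $B(x,n_i)$, so it has at most $D^{n_i+1}$ points. Hence $\log N_f(r_i)/r_i^p\to0$, and \ref{MarkovThm} applies.
\end{proof}

\begin{Corollary}\label{SuperreflexiveCor}
A graph $X$ of bounded degree has Property A in each of the following cases:\\
a. $X$ has Markov type $p$ for some $p>1$,\\
b. $X$ embeds quasi-isometrically in a superreflexive Banach space,\\
c. $\alpha_M(X)>1/2$, where $M$ is $L_q$ or $S_q$ with $2\le q<\infty$, or $M$ is an Alexandrov space of non-negative curvature.
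\end{Corollary}

\begin{proof}
For a) use $f=\mathrm{id}_X$ in \ref{CompressionCor}. For b) and c) use \ref{ExamplesRemark}.
\end{proof}

In particular, a finitely generated group is exact if its Cayley graph satisfies one of these conditions.

\section{Hilbert space compression}\label{HilbertSection}

Proposition \ref{KernelProp} is quantitative, so it yields Hilbert space embeddings with explicit compression.

\begin{Theorem}\label{HilbertThm}
If $X$ is a graph of bounded degree and $M$ has large scale Markov type $p$, then
$$\alpha_{l_2}(X)\ge\frac{p\cdot\alpha_M(X)-1}{2}.$$
\end{Theorem}

\begin{proof}
We may assume $\alpha_M(X)>1/p$. Consider $\alpha>1/p$ and a Lipschitz map $f:X\to M$ such that $\rho_f(n)\ge cn^\alpha$ for some $c>0$ and all large $n$. Let $D\ge2$ bound the degrees, and pick $T>0$ with $e_f(1,t)\le T\cdot t^{1/p}$ for all $t\ge1$.

For all $j$ starting from a sufficiently large $j_0$, apply \ref{KernelProp} to the partition of $X$ into points with
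$$R=1,\qquad r=\frac c2\cdot2^{j\alpha},\qquad t=\Bigl\lfloor\Bigl(\frac r{30T}\Bigr)^p\Bigr\rfloor,\qquad N=D^{2^j+1}.$$
That is legitimate, as $r<\rho_f(2^j)$ implies $H(x)\subset B(x,2^j)$. We obtain maps $\xi_j:X\to l_2(X)$ such that
\begin{equation}\label{EdgeEstimate}
\|\xi_j(x)-\xi_j(y)\|_2^2\le C\cdot2^{j(1-p\alpha)}\quad\text{for adjacent }x,y,
\end{equation}
with $C$ independent of $j$.

If $d(x,y)>2^{j+1}$, then $H(x)$ and $H(y)$ are disjoint. The restriction of $\xi_j(x)$ to $H(x)$ has squared norm at least $4/5$, while that of $\xi_j(y)$ has squared norm at most $1/5$. Therefore
\begin{equation}\label{FarEstimate}
\|\xi_j(x)-\xi_j(y)\|_2\ge\frac2{\sqrt5}-\frac1{\sqrt5}=\frac1{\sqrt5}.
\end{equation}

Fix a vertex $o$ and a number $0<\gamma<(p\alpha-1)/2$. Define
$$\Phi(x)=\bigoplus_{j\ge j_0}2^{j\gamma}\cdot(\xi_j(x)-\xi_j(o)).$$
The series $\sum_j2^{j(2\gamma+1-p\alpha)}$ converges. By \eqref{EdgeEstimate} and connectedness of $X$, the map $\Phi$ is well defined and Lipschitz, with values in a separable Hilbert space. If $2^{j+1}<d(x,y)\le2^{j+2}$ and $j\ge j_0$, then \eqref{FarEstimate} gives
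$$\|\Phi(x)-\Phi(y)\|\ge\frac1{\sqrt5}\Bigl(\frac{d(x,y)}4\Bigr)^\gamma.$$
Thus $\alpha_{l_2}(X)\ge\gamma$. Take the supremum over $\gamma$ and $\alpha$.
\end{proof}

\begin{Corollary}\label{LqCor}
Let $X$ be a graph of bounded degree.\\
a. If $2\le q<\infty$, then $\alpha_{L_q}(X)-\frac12\le\alpha_{l_2}(X)\le\alpha_{L_q}(X)$.\\
b. If $X$ has Markov type $p>1$, then $\alpha_{l_2}(X)\ge(p-1)/2$.\\
c. If $X$ embeds quasi-isometrically in a superreflexive space, then $\alpha_{l_2}(X)>0$.
\end{Corollary}

\begin{proof}
The second inequality in a) holds because $l_2$ embeds isometrically in $L_q$. The rest follows from \ref{HilbertThm} and \ref{ExamplesRemark}.
\end{proof}

Thus a graph as in the problem of Arzhantseva and Tessera must have $L_q$ compression exponent at most $1/2$ for every $q\ge2$.

\begin{Problem}
For a fixed $q>2$, what is the supremum of $\alpha_{L_q}(X)-\alpha_{l_2}(X)$ over all graphs $X$ of bounded degree?
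\end{Problem}

\section{Graphs of large girth and optimal exponents}\label{GirthSection}

The purpose of this section is to show that the exponents in Section \ref{PropASection} cannot be improved. The examples come from two known results:\\
1. (Ostrovskii \cite{Ost1}) There are finite connected $3$-regular graphs $G_n$, with girth tending to infinity, that embed in $l_1$ with uniformly bounded distortion.\\
2. (Willett \cite{Willett}) The coarse disjoint union of a sequence of finite connected $3$-regular graphs with girth tending to infinity does not have Property A.

\begin{Proposition}\label{ExampleProp}
There is a graph $Y$ of bounded degree without Property A such that $(Y,d^{1/p})$ has a bi-Lipschitz embedding in $L_p$ for every $1\le p<\infty$.
\end{Proposition}

\begin{proof}
Pick a vertex $o_n$ of $G_n$ and identify it with the vertex $n^2$ of the ray $\{0,1,2,\ldots\}$. The resulting graph $Y$ contains the coarse disjoint union of the graphs $G_n$, so it does not have Property A.

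Choose $1$-Lipschitz embeddings $g_n:G_n\to l_1$ with uniformly Lipschitz inverses and with $g_n(o_n)=0$. Map $Y$ to the $l_1$-sum of $\mathbb R$ and countably many copies of $l_1$ as follows. The ray goes to $\mathbb R$. A vertex $x\in G_n$ goes to the vector having $n^2$ in $\mathbb R$ and $g_n(x)$ in the $n$-th copy of $l_1$. That is a bi-Lipschitz embedding of $Y$ in $l_1$.

Finally, send $u\in l_1$ to the function $J(u)$ on $\mathbb N\times\mathbb R$ given by
$$J(u)(i,\cdot)=\mathbf 1_{(0,u_i)}-\mathbf 1_{(u_i,0)}.$$
Then $\|J(u)-J(v)\|_p^p=\|u-v\|_1$.
\end{proof}

In particular, the Hilbert space contains a subset without Property A whose $r$-balls have at most $e^{C(r^2+1)}$ points. So the growth assumption in \ref{MarkovThm} is optimal.

For an infinite-dimensional Banach space $E$, let $p_E\in[1,2]$ be the supremum of the numbers $p$ such that $E$ has Rademacher type $p$.

\begin{Theorem}\label{UMDThm}
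Let $E$ be an infinite-dimensional Banach space.\\
a. There is a graph $Y$ of bounded degree without Property A and a Lipschitz map $f:Y\to E$ with $\rho_f(n)\ge cn^{1/p_E}$ for some $c>0$ and all $n$.\\
b. If $E$ is a UMD space, then every graph $X$ of bounded degree with $\alpha_E(X)>1/p_E$ has Property A.
\end{Theorem}

\begin{proof}
a. Put $p=p_E$. By the Maurey--Pisier theorem \cite{MP}, $l_p$ is finitely representable in $E$, and hence so is $L_p$. Therefore finite subsets of the space $(Y,d^{1/p})$ from \ref{ExampleProp} embed in $E$ with uniformly bounded distortion. A locally finite metric space with that property has a bi-Lipschitz embedding in $E$ \cite{Ost2}. The embedding is Lipschitz for the graph metric, as $d^{1/p}\le d$ on $Y$.

b. Since $\alpha_E(X)\le1$, we can choose $1<p<p_E$ with $\alpha_E(X)>1/p$. A UMD space of Rademacher type $p$ has martingale type $p$ \cite{HNVW}, and so it has an equivalent $p$-uniformly smooth norm \cite{Pisier}. Apply \ref{ExamplesRemark}b) and \ref{CompressionCor}.
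\end{proof}

Thus for $E=L_q$ or $E=S_q$, $1<q<\infty$, the threshold is exactly $\max(1/q,1/2)$.

\begin{Remark}
The threshold in non-negative curvature is also $1/2$. Indeed, Andoni, Naor, and Neiman \cite{ANN} embed the square root of every finite metric, with distortion arbitrarily close to $1$, in one Alexandrov space of non-negative curvature. By \ref{SuperreflexiveCor}, any exponent above $1/2$ forces Property A on a graph of bounded degree.
\end{Remark}

A Banach space of Markov type $p>1$ is superreflexive \cite{OpenAI}, so Markov type of the target cannot take \ref{SuperreflexiveCor}b) any further. By \ref{UMDThm}a), that statement fails for every space $E$ with $p_E=1$.

\begin{Problem}
Does every non-superreflexive Banach space contain a quasi-isometric copy of a graph of bounded degree without Property A?
\end{Problem}

\section{Exactness of groups}\label{GroupsSection}

In this section countable groups are equipped with proper left-invariant metrics. They need not be finitely generated, and the spaces on which they act need not be proper.

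\begin{Corollary}\label{ActionCor}
Suppose a countable group $\Gamma$ acts by isometries on a space $M$ of large scale Markov type $p$. If some $o\in M$ satisfies
$$\liminf_{r\to\infty}\frac{\log|\{g\in\Gamma\mid d(o,go)\le r\}|}{r^p}=0,$$
then $\Gamma$ is exact.
\end{Corollary}

\begin{proof}
The orbit map $f(g)=go$ is bornologous, as balls in $\Gamma$ are finite. The set $f^{-1}(B(f(g),r))$ is a left translate of $\{k\in\Gamma\mid d(o,ko)\le r\}$. Use \ref{GrowthObs}a) and \ref{MarkovThm}.
\end{proof}

By \ref{ExamplesRemark}e), a countable group is therefore exact if it acts on a geodesic hyperbolic space with orbit growth $e^{o(r^2)}$. That includes groups of finite critical exponent acting on the infinite-dimensional real hyperbolic space.

Our last application concerns a closed Riemannian manifold $(W,\sigma)$ of dimension $n$. For a volume preserving diffeomorphism $g$ put
$$\lambda(g)=\Bigl(\int_W(\log\|D_xg\|)^2\,dx\Bigr)^{1/2}.$$
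Gong, Wu, and Yu \cite{GWY} proved the Novikov conjecture for countable groups of such diffeomorphisms on which $\lambda$ is proper. A quantitative form of that assumption gives exactness.

\begin{Corollary}
Let $\Gamma$ be a countable group of volume preserving diffeomorphisms of $W$. If
$$|\{g\in\Gamma\mid\lambda(g)\le r\}|\le e^{o(r^2)},$$
then $\Gamma$ is exact.
\end{Corollary}

\begin{proof}
Let $P$ be the space of positive definite $n\times n$ matrices of determinant $1$, with the metric $d(A,B)=\|\log(A^{-1/2}BA^{-1/2})\|_{\mathrm{HS}}$. It is a homogeneous Hadamard manifold, so it has finite Assouad--Nagata dimension \cite{LS}. By \ref{ExamplesRemark}d), it has Markov type $2$. Integrating the defining inequality over $W$, we see that $M=L_2(W,P)$ has Markov type $2$.

A measurable orthonormal frame on $W$ identifies $M$ with the space of measurable Riemannian metrics that have the same volume element as $\sigma$ and are at finite $L_2$-distance from it. The group $\Gamma$ acts on $M$ isometrically by push-forward. The largest eigenvalue of $g^*\sigma$ with respect to $\sigma$ at $x$ is $\|D_xg\|^2\ge1$, so
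$$d(\sigma,g_*\sigma)=d(g^*\sigma,\sigma)\ge2\lambda(g).$$
Apply \ref{ActionCor} with $o=\sigma$ and $p=2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANN} A. Andoni, A. Naor, O. Neiman, \emph{Snowflake universality of Wasserstein spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 657--700.

\bibitem{AGS} G. Arzhantseva, E. Guentner, J. \v Spakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. 22 (2012), 22--36.

\bibitem{AT} G. Arzhantseva, R. Tessera, \emph{Relative expanders}, Geom. Funct. Anal. 25 (2015), 317--341.

\bibitem{ANP} T. Austin, A. Naor, Y. Peres, \emph{The wreath product of $\mathbb Z$ with $\mathbb Z$ has Hilbert compression exponent $2/3$}, Proc. Amer. Math. Soc. 137 (2009), 85--90.

\bibitem{Ball} K. Ball, \emph{Markov chains, Riesz transforms and Lipschitz maps}, Geom. Funct. Anal. 2 (1992), 137--172.

\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma, A. Yadin, \emph{Disorder, entropy and harmonic functions}, Ann. Probab. 43 (2015), 2332--2373.

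\bibitem{BNSWW} J. Brodzki, G. A. Niblo, J. \v Spakula, R. Willett, N. Wright, \emph{Uniform local amenability}, J. Noncommut. Geom. 7 (2013), 583--603.

\bibitem{CDV} M. Cencelj, J. Dydak, A. Vavpeti\v c, \emph{Coarse amenability versus paracompactness}, J. Topol. Anal. 6 (2014), 125--152.

\bibitem{DLP} J. Ding, J. R. Lee, Y. Peres, \emph{Markov type and threshold embeddings}, Geom. Funct. Anal. 23 (2013), 1207--1229.

\bibitem{Elek} G. Elek, \emph{Uniform local amenability implies Property A}, Proc. Amer. Math. Soc. 149 (2021), 2573--2577.

\bibitem{EK} A. Erschler, A. Karlsson, \emph{Homomorphisms to $\mathbb R$ constructed from random walks}, Ann. Inst. Fourier 60 (2010), 2095--2113.

\bibitem{GWY} S. Gong, J. Wu, G. Yu, \emph{The Novikov conjecture, the group of volume preserving diffeomorphisms and Hilbert--Hadamard spaces}, Geom. Funct. Anal. 31 (2021), 206--267.

\bibitem{GK} E. Guentner, J. Kaminker, \emph{Exactness and uniform embeddability of discrete groups}, J. London Math. Soc. 70 (2004), 703--718.

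\bibitem{HR} N. Higson, J. Roe, \emph{Amenable group actions and the Novikov conjecture}, J. Reine Angew. Math. 519 (2000), 143--153.

\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar, L. Weis, \emph{Analysis in Banach Spaces, Vol. I}, Springer, 2016.

\bibitem{JR} W. B. Johnson, N. L. Randrianarivony, \emph{$l_p$ ($p>2$) does not coarsely embed into a Hilbert space}, Proc. Amer. Math. Soc. 134 (2006), 1045--1050.

\bibitem{KV} V. A. Kaimanovich, A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.

\bibitem{LS} U. Lang, T. Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. 2005, no. 58, 3625--3655.

\bibitem{LMN} N. Linial, A. Magen, A. Naor, \emph{Girth and Euclidean distortion}, Geom. Funct. Anal. 12 (2002), 380--394.

\bibitem{MP} B. Maurey, G. Pisier, \emph{S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach}, Studia Math. 58 (1976), 45--90.

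\bibitem{NP} A. Naor, Y. Peres, \emph{Embeddings of discrete groups and the speed of random walks}, Int. Math. Res. Not. 2008, Art. ID rnn076.

\bibitem{NPSS} A. Naor, Y. Peres, O. Schramm, S. Sheffield, \emph{Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces}, Duke Math. J. 134 (2006), 165--197.

\bibitem{Ohta} S. Ohta, \emph{Markov type of Alexandrov spaces of non-negative curvature}, Mathematika 55 (2009), 177--189.

\bibitem{OpenAI} OpenAI, \emph{Nontrivial Markov type forces superreflexivity}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{Ost1} M. I. Ostrovskii, \emph{Low-distortion embeddings of graphs with large girth}, J. Funct. Anal. 262 (2012), 3548--3555.

\bibitem{Ost2} M. I. Ostrovskii, \emph{Embeddability of locally finite metric spaces into Banach spaces is finitely determined}, Proc. Amer. Math. Soc. 140 (2012), 2721--2730.

\bibitem{Oz1} N. Ozawa, \emph{Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris S\'er. I Math. 330 (2000), 691--695.

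\bibitem{Oz2} N. Ozawa, \emph{Metric spaces with subexponential asymptotic dimension growth}, Internat. J. Algebra Comput. 22 (2012), 1250011.

\bibitem{Pisier} G. Pisier, \emph{Martingales with values in uniformly convex spaces}, Israel J. Math. 20 (1975), 326--350.

\bibitem{Salez} J. Salez, \emph{Sparse expanders have negative curvature}, Geom. Funct. Anal. 32 (2022), 1486--1513.

\bibitem{Sion} M. Sion, \emph{On general minimax theorems}, Pacific J. Math. 8 (1958), 171--176.

\bibitem{Super} \emph{A super-reflexive Banach space whose unit sphere does not uniformly embed into Hilbert space}, preprint, arXiv:2612.22918, 2026.

\bibitem{Tu} J.-L. Tu, \emph{Remarks on Yu's ``property A'' for discrete metric spaces and groups}, Bull. Soc. Math. France 129 (2001), 115--139.

\bibitem{Willett} R. Willett, \emph{Property A and graphs with large girth}, J. Topol. Anal. 3 (2011), 377--384.

\bibitem{Yu} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000), 201--240.

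\end{thebibliography}
\end{document}
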